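\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Partition functions and the superstring measure ansatz]{Fermionic partition functions, trigonal curves and the superstring measure ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

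\begin{abstract}
The ansatz of D'Hoker--Phong and Cacciatori--Dalla Piazza--van Geemen for the chiral superstring measure asks for holomorphic modular forms of weight eight on the moduli spaces of even spin curves which factorize when the curve splits. Solutions are known up to genus five. We prove that there is no solution in genus six or higher, and we classify the solutions in lower genus. The proof compares a hypothetical solution with the partition functions of the fermionic conformal field theories of central charge $16$, one of which does not come from a lattice, and finds an obstruction on the trigonal curves of genus six.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we use partition functions of two-dimensional conformal field theories to answer a question about spin curves which comes from superstring perturbation theory.

After computing the chiral superstring measure in genus two \cite{DP02}, D'Hoker and Phong proposed to find it in higher genus from its modularity and its behaviour under degeneration \cite{DP05}. Cacciatori, Dalla Piazza and van Geemen \cite{CDG} gave the proposal its standard form. Let $\cS_g^+$ be the moduli space of genus $g$ curves with an even spin structure, and let $\lambda$ be the Hodge line bundle. The measure should be the bosonic string measure times a \emph{holomorphic} section $\Xi^{(g)}$ of $\lambda^{8}$ on $\cS_g^+$, subject to two constraints.
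\begin{itemize}
\item[(A1)] In genus one, with characteristic zero, $\Xi^{(1)}$ is $\xi:=\frac1{16}\theta_{00}^8\theta_{01}^4\theta_{10}^4$.
\item[(A2)] When the curve degenerates to a union of two curves of genera $k$ and $g-k$, both with even spin structure, $\Xi^{(g)}$ tends to $\Xi^{(k)}\Xi^{(g-k)}$.
\end{itemize}
We call a sequence $\Xi^{(1)},\dots,\Xi^{(g)}$ with these properties a \textbf{solution in genus $g$}. One often requires also that the cosmological constant vanishes, that is, that the sum of $\Xi^{(g)}$ over the even spin structures is zero.

Solutions were found in genus three in \cite{CDG} and in genus four in \cite{Gru,CDG4}. Grushevsky \cite{Gru} conjectured a formula for every genus, contingent on the existence of certain roots of products of theta constants. Salvati Manni \cite{SM} showed that it is well defined in genus five; see also \cite{GSM}. Oura, Poor, Salvati Manni and Yuen \cite{OPSY} built a solution in genus five from lattice theta series. They proved uniqueness among Siegel modular forms in genus four, and left uniqueness in genus five open. On the hyperelliptic locus the constraints can be solved in every genus \cite{PY}.

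Existence in genus six has remained open. It was shown in \cite{DMS,DSS} that the known forms do not give a solution with all the required properties. This left the possibility of a solution made of other forms, in particular of forms defined only on the moduli space of curves. Our main result excludes it. We denote by $J^{(g)}$ the Schottky form, the difference of the theta series of $E_8\oplus E_8$ and $D_{16}^+$.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item For $g\leq 4$ there is exactly one solution in genus $g$. The solutions in genus five form an affine line $\Xi^{(5)}+\C J^{(5)}$, and exactly one of them has vanishing cosmological constant.
\item For $g\geq 6$ there is no solution in genus $g$.
\end{enumerate}
\end{theorem}

In the second statement we impose no condition on the cosmological constant, and we do not assume that the forms extend to the Siegel upper half space. In particular, no choice of roots turns the formula of \cite{Gru} into a solution in genus six. In fact we prove more.

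\begin{theorem}\label{thm:cusp}
For $g\geq 6$, every cusp form of weight eight on $\cS_g^+$ vanishes on the stable curves with $g$ elliptic tails, each carrying an even spin structure.
\end{theorem}

The method comes from the work of Carpi and Codogni \cite{CC}. They show that the partition function of a holomorphic vertex operator algebra is a Teichm\"uller modular form, whether or not the algebra comes from a lattice, and that its expansion at the boundary is governed by the states of low weight. A difference of partition functions with the same low weight data vanishes to high order at the boundary, and the slope of $\oM_g$ can then force it to be zero \cite[Section 9]{CC}. We apply this idea to fermionic theories of central charge $16$, and follow it up to the genus where the slope inequality becomes an equality.

Let us explain the role of these theories, starting from genus one. There are seven self-dual vertex operator superalgebras of central charge $16$ with non-zero odd part \cite{BLTZ,HoM}. They are distinguished by the number $N\in\{0,1,2,4,8,16,32\}$ of their states of weight $1/2$. Six come from lattices. The one with $N=1$, related to $E_8$ at level two, does not. Their normalized partition functions $Z_N$ satisfy
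\[
Z_N^{(1)}=\zeta+N\xi,\qquad \zeta:=\theta_{00}^{16}-32\xi .
\]
So $\xi$ is a first divided difference of $Z^{(1)}_N$ with respect to $N$, and the natural candidate for $\Xi^{(g)}$ is a $g$-th divided difference of $Z_N^{(g)}$. With the six lattices, this is the construction of \cite{OPSY}. The seventh theory gives one more step, a candidate $D$ in genus six. It fails, but only by a non-zero multiple of $J^{(5)}$ on the boundary. If a solution $\Xi^{(6)}$ existed, then $\Xi^{(6)}-D$ would be a form with very simple boundary values.

We rule out such a form on a pencil of trigonal curves. In genus $g$ this pencil has slope $7+6/g$, which is greater than $8$ for $g\leq5$ and equal to $8$ for $g=6$. On the genus six pencil, a form with these boundary values must be a constant multiple of $J^{(6)}$, and the constant depends only on the boundary values. We can compute it by summing over spin structures. The same boundary values are realized by a theta series on the \emph{odd} spin curves, so we obtain two answers,
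\[
\frac{2\cdot 528}{2080}=\frac{33}{65}\qquad\text{and}\qquad \frac{2\cdot 496}{2016}=\frac{31}{63},
\]
and a contradiction. Along the way we determine all forms of weight eight in low genus.

\begin{theorem}\label{thm:span}
For $g=1,2,3,4,5$, the space of modular forms of weight eight on $\cS_g^+$ has dimension $3,4,5,6,8$ respectively. It is spanned by the forms $Z_N^{(g)}$ and the theta series of $E_8\oplus E_8$ and $D_{16}^+$.
\end{theorem}

The results of \cite{CC} concern purely even algebras, so we construct the forms $Z_N$ directly, and no vertex algebra is needed to check the proofs. The slope argument in Section \ref{S:low} has a Siegel counterpart in \cite{OPSY}. The comparison of partition functions through the two-point function of currents goes back to \cite{GV}, and the first order expansions used in Lemma \ref{lem:nonzero} are close to those of \cite{GSM,CSB,DSS}.

There were already reasons to doubt that the physical measure has the form of the ansatz. Supermoduli space is not projected for $g\geq5$ \cite{DW}, and in genus three the measure obtained from the super period matrix has a pole \cite{Wit,DFS}. These results concern ways of integrating over the odd moduli, and do not decide whether (A1) and (A2) can be solved. Conversely, our theorem says nothing about meromorphic forms, or about the measure on supermoduli space itself.

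\subsection*{Organization of the paper}
Section \ref{S:prelim} contains preliminaries on spin curves, modular forms and trigonal pencils. In Section \ref{S:boundary} we study the first three terms of the expansion of a form at the boundary. In Section \ref{S:partition} we construct the partition functions. Section \ref{S:low} treats genus at most five, and proves Theorem \ref{thm:main}(1) and Theorem \ref{thm:span}. Section \ref{S:six} is devoted to the obstruction in genus six, and proves Theorem \ref{thm:cusp} and Theorem \ref{thm:main}(2).

\section{Spin curves and modular forms}\label{S:prelim}

\subsection{Spin forms}
General references are \cite{ACG,Fay}. A point of the Teichm\"uller space $T_g$ gives a curve $C$, a symplectic basis $A_i,B_i$ of its homology, a column $\omega$ of normalized differentials, and a period matrix $\tau$. A spin structure $\eta$ is a square root of the canonical bundle $K$. It corresponds to a quadratic form $Q_\eta$ on $H_1(C,\Z/2)$ refining the intersection pairing \cite{Joh}, and to the characteristic $m=(m',m'')$ with $m'_i=Q_\eta(A_i)$ and $m''_i=Q_\eta(B_i)$. The parity of $h^0(\eta)$ is that of $m'\cdot m''$. There are
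\[
n_g^\pm=2^{g-1}(2^g\pm1)
\]
even and odd spin structures, and they form two connected \'etale covers $\cS_g^\pm$ of $\M_g$. We say that $\eta$ is Neveu--Schwarz (NS) along a simple loop $v$ if $Q_\eta(v)=0$, and Ramond (R) otherwise. The Dehn twist along a non-separating loop $v$ fixes $\eta$ exactly when $\eta$ is R along $v$. Separating twists fix every $\eta$.

\begin{definition}
A \textbf{spin form} of genus $g$ is a holomorphic section $F$ of $\lambda^8$ on $\cS_g^+\sqcup\cS_g^-$ which is locally bounded at the boundary of $\oM_g$. We denote the space of spin forms by $\F_g=\F_g^+\oplus\F_g^-$, and we put $\F_0^+=\C$.
\end{definition}

Concretely, $F$ is a collection of holomorphic functions $F[m]$ on $T_g$, permuted by the mapping class group with the usual factor of automorphy of weight eight. For $g\geq3$ boundedness is automatic. Indeed, the elementary symmetric functions of the $F[m]$ are sections of powers of $\lambda$ on $\M_g$, and all such sections extend to $\oM_g$; see \cite[Section 4.4]{CC}. For the same reason, holomorphic functions on $\cS_g^\pm$ are constant for $g\geq 3$.

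A Teichm\"uller modular form of weight eight is a spin form independent of $m$. An example is the trace $\Tr^\pm F$, the sum of the $F[m]$ over the even, respectively odd, characteristics.

Near a stable curve with one non-separating node, we take $A_g$ to be its vanishing cycle, trivialize $\lambda$ by $\omega_1\wedge\dots\wedge\omega_g$, and put
\[
u=e^{\pi i\tau_{gg}},\qquad q=u^2 .
\]
Then $q$ is a local equation of the boundary divisor $\delta_0$, and the other entries of $\tau$ are holomorphic. If $m'_g=1$, then $F[m]$ is holomorphic on $\oM_g$ near this curve. If $m'_g=0$, it is holomorphic on the double cover with coordinate $u$, and changing $m''_g$ amounts to changing the sign of $u$.

\subsection{Elliptic tails}
A modular form on $\cS_1^+$ is a triple $f[00],f[01],f[10]$.

\begin{lemma}\label{lem:genusone}
Let $f$ be a modular form of weight $k<12$ on $\cS_1^+$. If $f[00]=O(u^2)$ and $f[10]=O(q)$, then $f=0$.
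\end{lemma}
\begin{proof}
We have $f[01](\tau)=f[00](\tau+1)$. So the product of the three components is a form of level one and weight $3k<36$ which is $O(q^3)$, hence zero.
\end{proof}

For $f\in\F_1^+$ define numbers $\Phi f$, $\Psi f$, $\Phi'f$ by
\[
f[00]=\Phi f+(\Psi f)u+O(u^2),\qquad f[10]=\Phi'f+O(q).
\]
They determine $f$ by Lemma \ref{lem:genusone}. Their values on $\zeta$, $\xi$ and $E_4^2$ are $(1,0,0)$, $(0,1,0)$ and $(1,0,1)$, so these three forms are a basis of $\F_1^+$.

The value of a spin form on a curve with a separating node does not depend on the attaching points, since these move in complete curves on which $\lambda$ is trivial. Restricting to curves with an elliptic tail with even spin structure, and applying the three functionals to the tail, we get operators
\[
\Phi,\Psi,\Phi'\colon \F_g^\pm\to\F_{g-1}^\pm\qquad(g\geq2).
\]
They commute, because two tails can be exchanged. We call $F$ a \textbf{cusp form} if $\Phi F=\Phi'F=0$. By Proposition \ref{prop:terms} below, this means that $F$ vanishes along $\delta_0$.

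For $F\in\F_g^+$, let $\rho(F)\in(\F_1^+)^{\otimes g}$ be the restriction of $F$ to the curves with $g$ even elliptic tails. Its coordinates are the values on $F$ of the monomials of degree $g$ in $\Phi,\Psi,\Phi'$. In particular,
\begin{equation}\label{eq:rhocusp}
\rho(F)=(\Psi^gF)\,\xi^{\otimes g}\quad\text{if $F$ is a cusp form.}
\end{equation}

\subsection{The Schottky form and trigonal pencils}\label{SS:pencil}
The form $J^{(g)}=\Theta_{E_8\oplus E_8}-\Theta_{D_{16}^+}$ satisfies $\Phi J^{(g)}=\Phi'J^{(g)}=J^{(g-1)}$ and $\Psi J^{(g)}=0$. It is classical that it vanishes on $\M_g$ for $g\leq4$. We use the following result.

\begin{theorem}[Grushevsky--Salvati Manni \cite{GSM}]\label{thm:GSM}
The divisor of $J^{(5)}$ on $\M_5$ is the closure of the trigonal locus, with multiplicity one.
\end{theorem}

The multiplicity is one because the trigonal divisor has class $8\lambda$ on $\M_5$ \cite{HM}.

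For $2\leq g\leq6$ consider the following very ample linear system of genus $g$ curves. If $g$ is even, take the curves of bidegree $(3,\frac{g+2}2)$ on $\PP^1\times\PP^1$. If $g$ is odd, take the plane curves of degree $\frac{g+5}{2}$ with a fixed point of multiplicity $\frac{g-1}2$, on the blow-up of that point. The system contains the general curve for $g\leq4$, and the general trigonal curve for $g=5$.

Let $\B\cong\PP^1$ be a Lefschetz pencil in this system. Its vanishing cycles are conjugate up to sign and span the homology of the fibre. So none of them is separating, and all singular fibres are irreducible with one node. The pencil meets $\delta_0$ transversally. It has $3g+6$ base points, and the usual computation of Euler characteristics gives
\[
\deg_\B\lambda=g,\qquad \deg_\B\delta_0=4+(3g+6)+4(g-1)=7g+6 .
\]
Therefore $\lambda^8(-\delta_0)$ has degree $g-6$ on $\B$. For $g=6$, let $\sigma$ be a section of $\lambda^8$ on $\B$ whose zeros are the $48$ singular fibres. Let $\widetilde\B\to\B$ be the smooth complete curve, possibly disconnected, which parametrizes the spin structures on the fibres. The degree computation gives at once the following.

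\begin{lemma}\label{lem:pencil}
Suppose that, on a connected component of $\widetilde\B$, the spin form $F$ is $O(s)$ over each singular fibre, where $s$ is a local parameter of $\B$. If $g\leq5$, then $F$ vanishes on this component. If $g=6$, it is a constant multiple of $\sigma$ there.
\end{lemma}

\section{The expansion at a non-separating node}\label{S:boundary}

Let $C$ be a smooth curve of genus $g-1\geq1$, with period matrix $\tau'$. For $x,y\in C$, let $X_{x,y}$ be the stable curve obtained by identifying $x$ and $y$. For $x=y$ it is $C$ with a nodal elliptic tail. These curves form a family over $C\times C$, along which the off-diagonal block of $\tau$ is $z=\int_y^x\omega$. We denote the diagonal of $C\times C$ by $\Delta$.

Fix a spin structure $\eta$ on $C$, with characteristic $\mu$. Extend it to an NS characteristic $m$ by $m'_g=m''_g=0$. In local coordinates $(w,q)$ on $\oM_g$ we can write
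\begin{equation}\label{eq:exp}
F[m]=f_0(w)+f_1(w)u+f_2(w)u^2+\cdots .
\end{equation}
The functions $f_0$ and $f_1$ on the boundary do not depend on the choice of $w$. Neither does $f_2$, if $f_0$ and $f_1$ vanish identically. For an R characteristic we again write $f_0$ for the boundary value.

\begin{lemma}\label{lem:bundle}
On $C\times C$, the NS coefficient $f_0$ is a holomorphic function, and $f_1$ is a holomorphic section of $\eta\boxtimes\eta(\Delta)$. Let $H$ be a linear combination of NS components of spin forms, possibly with different $\eta$, and suppose that its coefficients $f_0$ and $f_1$ vanish identically near $C\times C$. Then its coefficient $f_2$ is a symmetric holomorphic section of $K\boxtimes K(2\Delta)$.
\end{lemma}
\begin{proof}
The argument is the usual one for Fourier--Jacobi coefficients. Moving $x$ and $y$ along loops changes the homology basis by a unipotent transformation with trivial factor of automorphy. It replaces $z$ with $z+\tau'a+b$, for some $a,b\in\Z^{g-1}$, and $\tau_{gg}$ with $\tau_{gg}+2a\cdot z+a\cdot\tau'a$, up to Dehn twists along $A_g$. It fixes $\mu$ and changes $m''_g$ by $a\cdot\mu''+b\cdot\mu'$. Hence, in the cases of the statement, $f_k$ is multiplied by the $k$-th power of
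\[
(-1)^{a\cdot\mu''+b\cdot\mu'}\exp(-\pi i\,a\cdot\tau'a-2\pi i\,a\cdot z).
\]
This is the factor of automorphy of $\theta[\mu](z)$. The corresponding line bundle on the Jacobian pulls back to $\eta\boxtimes\eta(\Delta)$ under the difference map \cite[Chapter II]{Fay}. Its square is $K\boxtimes K(2\Delta)$, for every $\eta$. The coefficients are holomorphic along $\Delta$, because \eqref{eq:exp} is valid near $X_{x,x}$ too. Finally, exchanging $x$ and $y$ changes the signs of $A_g$ and $B_g$, which preserves $u$, $m$ and the frame of $\lambda^8$.
\end{proof}

\begin{proposition}\label{prop:terms}
Let $F\in\F_g^\pm$, with $g\geq2$.
\begin{enumerate}
\item The boundary value $f_0$ is $\Phi F(C,\eta)$ in the NS case, and $\Phi'F(C)$ in the R case. The form $\Phi'F$ does not depend on the spin structure of the given parity.
\item If $h^0(C,\eta)>0$, then $\Psi F(C,\eta)=0$.
\item If $F$ is even and $\Psi F=0$, then $f_1=0$.
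\end{enumerate}
\end{proposition}
\begin{proof}
(1) In the NS case $f_0$ is constant on $C\times C$, and we evaluate it on $\Delta$. In the R case, the transformation in the proof of Lemma \ref{lem:bundle} replaces $\mu$ with $\mu+(a,b)$, and all pairs $(a,b)$ occur. So the R characteristics of a given parity form a connected finite cover of $C\times C$, on which $f_0$ is constant. We evaluate it at any point over $\Delta$ where the tail has characteristic $[10]$.

(2) The bundle $\eta\boxtimes\eta(\Delta)$ is trivial on $\Delta$, and the restriction of $f_1$ to $\Delta$ is $\Psi F(C,\eta)$. Suppose that this is not zero. Choose a section of $\eta$ and a point $y$ where it does not vanish. The product of this section with $f_1(\cdot,y)$ is a differential on $C$ with exactly one simple pole, which is impossible.

(3) Since $f_1$ vanishes on $\Delta$, it lies in $H^0(\eta)\otimes H^0(\eta)$. This space is zero for a general even spin curve, so $f_1=0$ everywhere by continuity.
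\end{proof}

The next coefficient is not determined by the restriction to elliptic tails, but the ambiguity is only a quadric through the canonical curve. Note that the two forms below may have different parities.

\begin{proposition}\label{prop:quadric}
Let $F_1\in\F_g^{\epsilon_1}$ and $F_2\in\F_g^{\epsilon_2}$ both have $f_1=0$. Suppose that $\Phi F_1$ and $\Phi F_2$ are the same Teichm\"uller modular form, and likewise $\Phi'F_1$ and $\Phi'F_2$. Let $m_1,m_2$ be NS characteristics of parities $\epsilon_1,\epsilon_2$, and put $H=F_1[m_1]-F_2[m_2]$.

Then $H=f_2u^2+O(u^3)$, where $f_2$ is an element of $\operatorname{Sym}^2H^0(C,K)$ vanishing on $\Delta$. If $C$ is trigonal of genus five, and $x\neq y$ lie in one fibre of the trigonal map, then $f_2(x,y)=0$.
\end{proposition}
\begin{proof}
Proposition \ref{prop:terms}(1) gives $H=O(u^2)$. Let $\eta_1,\eta_2$ be the spin structures induced on $C$. Consider the curves $C'\cup_xE$, where $C'$ is close to $C$ and $E$ is any smooth or nodal elliptic curve with an even spin structure. Combining $\eta_1$ and $\eta_2$ with the spin structure of $E$, we extend $H$ to a neighbourhood of all these curves. Near the NS cusp of $E$ we have $H=O(u^2)$. Near the R cusp we have $H=O(q)$, again by Proposition \ref{prop:terms}(1).

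Let $t$ be the smoothing parameter of the separating node, and let $t^kH_k$ be the leading term of $H$ in $t$. The conormal line to $\{t=0\}$ is $T_x^*C'\otimes T_0^*E$. So, for fixed $(C',x)$, the coefficient $H_k$ is a modular form of weight $8+k$ on $\cS_1^+$. It inherits the above vanishing at the two cusps. By Lemma \ref{lem:genusone}, we have $k\geq4$.

Thus $H$ is divisible by $t^4u^2$ near $X_{x,x}$, and $f_2$ vanishes to order at least four along $\Delta$ as a section of $K\boxtimes K(2\Delta)$. By Lemma \ref{lem:bundle}, it is a symmetric section of $K\boxtimes K$ vanishing on $\Delta$, that is, the bilinear form of a quadric containing the canonical curve. A fibre of the trigonal map spans a line, by Riemann--Roch. The quadric meets this line in a scheme of length at least three, so it contains it. Hence $f_2(x,y)=0$.
\end{proof}

\section{The partition functions of central charge sixteen}\label{S:partition}

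For each $N$ in
\[
I=\{0,1,2,4,8,16,32\}
\]
we construct spin forms $Z_N^{(g)}$, for all $g$. We write $Z_N^\pm$ for the even and odd parts, and we omit the genus when it is clear.

\subsection{Lattices}
The odd unimodular lattices of rank $16$ are \cite[Table 16.7]{CS}
\[
(D_8\oplus D_8)^+,\quad \Z\oplus A_{15}^+,\quad \Z^2\oplus(E_7\oplus E_7)^+,\quad \Z^4\oplus D_{12}^+,\quad \Z^8\oplus E_8,\quad \Z^{16}.
\]
They have $N=0,2,4,8,16,32$ vectors of norm one. Let $L$ be the one with $N$ such vectors. Choose a characteristic vector $e\in L$, so that $(e,x)\equiv(x,x)\bmod 2$ for $x\in L$, and $(e,e)\equiv0\bmod 8$. Put
\begin{equation}\label{eq:theta}
Z_N[m](\tau)=\sum_{x_i\in L+m'_ie/2}(-1)^{\sum_i m''_i(x_i,e)}\exp\Big(\pi i\sum_{i,k}\tau_{ik}(x_i,x_k)\Big).
\end{equation}
For $L=\Z^{16}$ this is $\theta[m]^{16}$. In general it transforms in the same way, as one checks on the standard generators of the symplectic group using Poisson summation and $8\mid(e,e)$. So $Z_N$ is a spin form. It factorizes on block diagonal matrices. Since $0\notin L+e/2$, its even part in genus one is $\zeta+N\xi$.

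Let $L_{\rm ev}$ be the even sublattice of $L$. Let $L'$ and $L''$ be the unions of $L_{\rm ev}$ with the vectors $x\in L+e/2$ such that $(x,e)$ is even, respectively odd. These are the two even unimodular neighbours of $L$. Summing \eqref{eq:theta} over $m$, with or without the sign $(-1)^{m'\cdot m''}$, gives
\begin{equation}\label{eq:trace}
\Tr^\pm Z_N=2^{g-1}(\Theta_{L'}\pm\Theta_{L''}).
\end{equation}

For $L=\Z^{16}$ both neighbours are $D_{16}^+$. For $L=(D_8\oplus D_8)^+$, in the glue notation of \cite{CS}, the lattice $L_{\rm ev}$ is generated by $D_8\oplus D_8$ and $[33]$. Adding $[30]$ gives $E_8\oplus E_8$, and adding $[22]$ gives $D_{16}^+$. We choose $e/2$ in the class $[30]$, so that
\begin{equation}\label{eq:traceodd}
\Tr^-Z_0=2^{g-1}J^{(g)}.
\end{equation}
Since this lattice has no vector of norm one, $Z_0$ has $f_1=0$ for both parities.

\subsection{The theory which does not come from a lattice}
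The theory with $N=1$ is the fermionization of the tensor square of the $E_8$ lattice theory with respect to the exchange of the two factors; see \cite{BLTZ,HoM}. This description suggests the following definition.

Let $a\in H^1(C,\Z/2)\cong H_1(C,\Z/2)$, and let $\pi\colon C_a\to C$ be the associated \'etale double cover, which is disconnected if $a=0$. The theta divisor of $C_a$ pulls back to the sum of two translates of the theta divisor of $C$. More precisely, in homology bases adapted to the cover, the quotient
\[
\left(\frac{\theta[\eta](z)\,\theta[\eta\otimes a](z)}{\theta[\pi^*\eta](\pi^*z)}\right)^8
\]
is non-zero and independent of $z$ and of $\eta$ \cite[Proposition 4.1]{Fay}. Hence it depends holomorphically on $(C,a)$. Let $P(C,a)$ be its product with $\Theta_{E_8}(C_a)$. For general $C$ we can take $z=0$ and $\eta$, $\eta\otimes a$ both even, so that
\begin{equation}\label{eq:P}
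P(C,a)=\frac{\Theta_{E_8}(C_a)}{\theta[\pi^*\eta](C_a)^8}\;\theta[\eta](C)^8\,\theta[\eta\otimes a](C)^8 .
\end{equation}
The first factor has weight zero, so $P$ is a holomorphic section of $\lambda^8$ on the moduli space of pairs $(C,a)$. Note that $P(C,0)=\Theta_{E_8\oplus E_8}(C)$. We define
\[
Z_1(C,\eta)=2^{-g}\sum_a(-1)^{Q_\eta(a)}P(C,a).
\]

\begin{proposition}\label{prop:Z1}
The section $Z_1$ is a spin form, it factorizes at separating nodes, and its even part in genus one is $\zeta+\xi$. Moreover $Z_1^-=0$ and $\Tr^+Z_1=2^g\Theta_{E_8\oplus E_8}$.
\end{proposition}
\begin{proof}
Let $C$ degenerate to $C_1\cup C_2$, with $C_1$ and $C_2$ general, and write $a=(a_1,a_2)$. In \eqref{eq:P} choose $\eta=(\eta_1,\eta_2)$ with $\eta_i$ and $\eta_i\otimes a_i$ even. The limit of $C_a$ is the union of the covers of $C_1$ and $C_2$, glued at two points. If $a_1$ or $a_2$ is zero, its components are of compact type. Otherwise its dual graph has one loop, whose vanishing cycle is a lift of the separating curve. Along this cycle $\pi^*\eta$ is NS, as $\eta$ is along the separating curve. In both cases $\Theta_{E_8}(C_a)$ and $\theta[\pi^*\eta](C_a)$ tend to the products of the corresponding values for the two covers. So $P(C,a)$ tends to $P(C_1,a_1)P(C_2,a_2)$. Since $Q_\eta(a)$ is additive, $Z_1$ factorizes.

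In genus one, the identities $\theta_{00}\theta_{01}(\tau)=\theta_{01}(2\tau)^2$ and $2\theta_{00}\theta_{10}(\tau)=\theta_{10}(\tau/2)^2$ give, for $a=0,A,B,A+B$,
\begin{align*}
P_0&=E_4(\tau)^2=1+O(u^2), & P_A&=E_4(2\tau)\theta_{01}(2\tau)^8=1+O(u^2),\\
P_B&=2^{-8}E_4(\tfrac\tau2)\theta_{10}(\tfrac\tau2)^8=u+O(u^2), & P_{A+B}&=P_B(\tau+1)=-u+O(u^2).
\end{align*}
Therefore
\begin{align*}
Z_1[00]&=\tfrac12(P_0+P_A+P_B-P_{A+B})=1+u+O(u^2),\\
Z_1[10]&=\tfrac12(P_0-P_A+P_B+P_{A+B})=O(u^2),
\end{align*}
and the even part is $\zeta+\xi$. Boundedness at the boundary is explicit in genus one and automatic for $g\geq3$. In genus two it follows by restriction from genus three.

We now have $Z_1^{(g)}=\Psi Z_1^{(g+1)}$, so $Z_1^-=0$ by Proposition \ref{prop:terms}(2). Hence $\Tr^+Z_1$ is the sum over all spin structures. In this sum only the term $a=0$ survives.
\end{proof}

\subsection{Divided differences}
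For every $N\in I$, factorization gives
\begin{equation}\label{eq:eigen}
\Phi Z_N^{(g)}=Z_N^{(g-1)},\qquad \Psi Z_N^{(g)}=NZ_N^{(g-1)},\qquad \Phi'Z_N^{(g)}=0 .
\end{equation}
For a subset $S\subset I$ put
\[
D_S=\sum_{N\in S}c_{N,S}\,Z_N^+,\qquad c_{N,S}=\prod_{N'\in S\setminus\{N\}}\frac1{N-N'} .
\]
The sum $\sum_N c_{N,S}N^k$ is $0$ for $k<|S|-1$ and $1$ for $k=|S|-1$. As $\rho(Z_N^+)=(\zeta+N\xi)^{\otimes g}$, we obtain
\begin{equation}\label{eq:rhoD}
\rho(D_S^{(g)})=\xi^{\otimes g}\ \text{ if }|S|=g+1,\qquad \rho(D_S^{(g)})=0\ \text{ if }|S|>g+1 .
\end{equation}

\section{The slope argument and the solutions in genus at most five}\label{S:low}

\begin{lemma}\label{lem:slope}
Let $2\leq g\leq5$, and let $F\in\F_g^\pm$ satisfy $\Phi F=\Phi'F=0$ and $f_1=0$. Then $F=0$ if $g\leq4$, and $F\in\C J^{(5)}$ if $g=5$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:terms}(1), we have $F=O(q)$ along $\delta_0$. By Lemma \ref{lem:pencil}, $F$ vanishes over the pencils of Section \ref{SS:pencil}. For $g\leq4$ these pass through the general curve. For $g=5$ they sweep out the trigonal divisor. By Theorem \ref{thm:GSM}, the quotient $F/J^{(5)}$ is then a holomorphic function on $\cS_5^\pm$, hence a constant.
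\end{proof}

\begin{proposition}\label{prop:kernel}
\begin{enumerate}
\item The map $\rho$ is injective on $\F_g^+$ for $g\leq4$. On $\F_5^+$ its kernel is $\C J^{(5)}$.
\item The form $Z_0^-$ is zero for $g\leq4$. In genus five it is $\frac1{31}J^{(5)}$.
\item We have $D_I^{(5)}=cJ^{(5)}$, with $c\neq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The case $g=1$ is trivial. If $\rho(F)=0$, then $\rho$ kills $\Phi F$, $\Psi F$ and $\Phi'F$, so these vanish by induction. We conclude by Proposition \ref{prop:terms}(3) and Lemma \ref{lem:slope}. Conversely, $\rho(J^{(5)})=0$ because $J^{(1)}=0$.

(2) In genus one there is one odd spin structure, so $Z_0^-=0$ by \eqref{eq:traceodd}. By induction, \eqref{eq:eigen} and Lemma \ref{lem:slope}, the form $Z_0^-$ is zero for $g\leq4$ and a multiple of $J^{(5)}$ for $g=5$. By \eqref{eq:traceodd}, the multiple is $16/496=1/31$.

(3) By (1) and \eqref{eq:rhoD}, we have $D_I^{(5)}=cJ^{(5)}$ for some $c$. By \eqref{eq:trace} and Proposition \ref{prop:Z1}, in genus five
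\[
\Tr^+Z_N=32\,\Theta_{D_{16}^+}+16\,k_NJ^{(5)},
\]
where $k_N\in\{0,1,2\}$, $k_1=2$ and $k_{32}=0$. Since $\sum_N c_{N,I}=0$, we get
\[
528\,c=16\sum_{N\in I}c_{N,I}k_N .
\]
The only difference of two elements of $I$ divisible by $31$ is $\pm(32-1)$. So the term $N=1$ has $31$ in its denominator, and no other term does. The sum is therefore not zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
A solution satisfies $\rho(\Xi^{(g)})=\xi^{\otimes g}$. Conversely, for each $g\leq5$ choose $\Xi^{(g)}$ with this property, which is possible by \eqref{eq:rhoD}. For $1\leq k<g$, the restriction of $\Xi^{(g)}$ to the even-even separating boundary and the product $\Xi^{(k)}\Xi^{(g-k)}$ have the same image under $\rho\otimes\rho$. As $k$ and $g-k$ are at most four, they are equal by Proposition \ref{prop:kernel}(1). So the solutions are exactly the forms with $\rho(\Xi^{(g)})=\xi^{\otimes g}$, and the same proposition describes them.

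By \eqref{eq:trace} and Proposition \ref{prop:Z1}, the trace of $D_S$ is a multiple of $J^{(g)}$ whenever $|S|\geq2$. Since $\Tr^+J^{(5)}=528J^{(5)}$, exactly one solution in genus five has trace zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:span}]
Let $F\in\F_g^+$. Since $\Phi'F$ does not depend on the spin structure, we have $\Psi\Phi'F=0$ and $\Phi'\Phi'F=\Phi\Phi'F$ for $g\geq2$. Hence $\rho(F)$ is determined by the $g+2$ numbers $\Phi^{g-k}\Psi^kF$, for $0\leq k\leq g$, and $\Phi^{g-1}\Phi'F$. On $Z_N^+$ these are $N^k$ and $0$. On $\Theta_{E_8\oplus E_8}$ the last one is $1$. By Vandermonde's determinant, all values are attained by combinations of these forms. We conclude by Proposition \ref{prop:kernel}(1).
\end{proof}

\begin{remark}
In \cite{DSS}, the genus five solutions of \cite{Gru} and \cite{OPSY} are combined to propose a further solution with vanishing cosmological constant. By Theorem \ref{thm:main}(1), any two solutions differ on $\M_5$ by a multiple of $J^{(5)}$, so no new one can arise in this way. On this point we disagree with \cite{DSS}, whose results we do not use.
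\end{remark}

\section{The obstruction in genus six}\label{S:six}

\begin{definition}
A form $F\in\F_6^\pm$ has \textbf{type $\alpha$}, where $\alpha\in\C$, if $\Phi F=\alpha J^{(5)}$, $\Phi'F=0$ and $f_1=0$.
\end{definition}

By \eqref{eq:eigen} and Proposition \ref{prop:kernel}(2), the odd form
\[
Y:=31\,Z_0^{-}\in\F_6^-
\]
has type $1$. We are going to prove that it has no even counterpart.

\begin{theorem}\label{thm:obstruction}
If an even spin form of genus six has type $\alpha$, then $\alpha=0$.
\end{theorem}

\subsection{The choice of the pencil}
From now on $\B$ is a Lefschetz pencil of curves of bidegree $(3,4)$ on $\PP^1\times\PP^1$. Each singular fibre has the form $X_{x,y}$, where $C$ is trigonal of genus five and $x\neq y$ lie in one fibre of the trigonal map.

\begin{lemma}\label{lem:nonzero}
We can choose $\B$ so that $J^{(6)}-Y$ does not vanish identically on the odd part of $\widetilde\B$.
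\end{lemma}
\begin{proof}
Let $m$ be an odd NS characteristic extending $\mu$, and put $H=J^{(6)}-Y[m]$. This is a combination of theta series, so on the Siegel upper half space
\[
H(\tau)=H_0(\tau')+\varphi(\tau',z)\,u^2+O(u^3),\qquad H_0=J^{(5)}-31Z_0^{(5)}[\mu].
\]
Here $\tau'$ is the upper left block of $\tau$. The function $H_0$ vanishes on the Jacobian locus by Proposition \ref{prop:kernel}(2). So Lemma \ref{lem:bundle} applies to the coefficient $f_2$ of $H$. Let us compute $f_2$ near $\Delta$, for a general trigonal curve $C$.

The roots $r$ of each of our three lattices have full rank and a single Coxeter number $h$. It is $30$ for $E_8\oplus E_8$ and $D_{16}^+$, and $14$ for $(D_8\oplus D_8)^+$. There are $16h$ roots, and $\sum_r(r,x)^2=2h(x,x)$. Write $\partial_z$ for the derivative in $\tau'$ in the direction $zz^T$. Expanding \eqref{eq:theta} in $z$, we find
\[
\varphi=480J^{(5)}-31\cdot224\,Z_0[\mu]+4\pi i\big(30\,\partial_zJ^{(5)}-14\cdot31\,\partial_zZ_0[\mu]\big)+O(|z|^4).
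\]
The first two terms vanish at $C$. In a local coordinate on $C$ we have $z=(x-y)\omega(y)+O((x-y)^2)$. The direction $\omega(y)\omega(y)^T$ is tangent to the Jacobian locus: it is the Schiffer variation at $y$. So $31Z_0[\mu]$ and $J^{(5)}$ have the same derivative in this direction, and
\begin{equation}\label{eq:phi}
\varphi(\tau',z)=64\pi i\,\big(\partial_{\omega(y)}J^{(5)}\big)(x-y)^2+O((x-y)^3).
\end{equation}

The coefficient $f_2$ is the sum of $\varphi$ and of the derivative of $H_0(\tau')$ with respect to $q$. By the variational formula for a pinched handle \cite[Chapter III]{Fay}, \cite{Yam}, the derivative of $\tau'$ with respect to $q$ is, modulo vectors tangent to the Jacobian locus, a constant times
\[
\mathcal E(x,y)^2\big(\omega(x)\omega(y)^T+\omega(y)\omega(x)^T\big),
\]
where $\mathcal E$ is the prime form. As $dH_0$ kills $\omega(y)\omega(y)^T$, this contribution is $O((x-y)^3)$. So $f_2$ also has the expansion \eqref{eq:phi}.

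It follows that $f_2$ is a symmetric holomorphic section $\beta$ of $K\boxtimes K$, and that $\beta(y,y)$ is a non-zero constant times $\partial_{\omega(y)}J^{(5)}$. Schiffer variations span the tangent space of $\M_5$, and $dJ^{(5)}\neq0$ at $C$ by Theorem \ref{thm:GSM}. So $\beta(y,y)$ is not identically zero.

Let $x_1+x_2+x_3$ be a general fibre of the trigonal map, and trivialize $K$ there by the differential of this map. The trace to $\PP^1$ of a holomorphic differential is zero, so $\sum_i\beta(x_1,x_i)=0$. Since $\beta(x_1,x_1)\neq0$, we may assume that $\beta(x_1,x_2)\neq0$.

Realize $C$ as a plane quintic with a node $p$, so that the $x_i$ lie on a line through $p$. The projections from $p$ and from $x_3$ map $C$ birationally onto a curve of bidegree $(3,4)$, and they identify $x_1$ with $x_2$. The image has arithmetic genus six, so it is $X_{x_1,x_2}$. A general pencil through this one-nodal curve is a Lefschetz pencil. On it, $H$ has a non-zero term in $u^2$.
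\end{proof}

We fix such a pencil. Choose a smooth base fibre and a distinguished system of paths to the singular fibres, with vanishing cycles $v_1,\dots,v_{48}$. The sheets of $\widetilde\B$ correspond to the quadratic forms $Q$ on the homology of the base fibre. The sheet $Q$ is NS at the $i$-th singular fibre exactly when $Q(v_i)=0$.

\begin{lemma}\label{lem:monodromy}
Every $Q$ vanishes on some $v_i$. For all $i$ and $k$, there are quadratic forms of both parities vanishing on $v_i$ and $v_k$.
\end{lemma}
\begin{proof}
If $Q(v_i)=1$ for all $i$, then $Q$ is invariant under monodromy. The base points give sections of the pencil, so $Q$ defines a square root of the canonical bundle of the generic fibre, rational over $\C(\B)$. Let $\Sigma$ be the blow-up of $\PP^1\times\PP^1$ at the base points, with exceptional curves $e_l$ and fibre class $X$. All fibres are irreducible, so for some integer $n$ the class
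\[
K_\Sigma+nX=(3n-2,4n-2)+(1-n)\sum_le_l
\]
is divisible by two in the Picard group. This requires $n$ to be both even and odd.

For the second claim, the classes $v_i$ and $v_k$ are non-zero modulo two, and lie in a non-degenerate subspace of dimension at most four. Choose $Q$ on this subspace vanishing on both. The parity can then be prescribed on the orthogonal complement.
\end{proof}

\subsection{Two computations of one constant}
The form $J^{(5)}$ vanishes at the normalization of every singular fibre. By Lemma \ref{lem:pencil}, we can therefore write
\[
J^{(6)}=\nu_J\,\sigma\quad\text{on }\B,\qquad \nu_J\in\C .
\]

\begin{proposition}\label{prop:constant}
Let $F\in\F_6^\epsilon$ have type $\alpha$. There is a constant $\nu(F)$ such that $F=\nu(F)\sigma$ on all sheets of $\widetilde\B$ of parity $\epsilon$. Moreover:
\begin{enumerate}
\item two forms of type $\alpha$ have the same constant, even if their parities differ;
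\item $n_6^\epsilon\,\nu(F)=2n_5^\epsilon\,\alpha\,\nu_J$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $s$ be a local parameter of $\B$ at a singular fibre. On the R sheets we have $F=O(q)$. On the NS sheets we have $F=\alpha J^{(5)}+O(u^2)$, where the first term is holomorphic in $s$ and vanishes at $s=0$. So $F=O(s)$ on all sheets. By Lemma \ref{lem:pencil}, the quotient $F/\sigma$ is a constant $\nu(F,Q)$ on each sheet $Q$.

Let $F_1$ and $F_2$ be forms of type $\alpha$, possibly equal. Let $Q_1$ and $Q_2$ be sheets of the corresponding parities which are both NS at the $i$-th singular fibre. By Proposition \ref{prop:quadric}, the difference of the two forms on these sheets is $O(u^3)=O(s^{3/2})$. Since $\sigma$ has a simple zero, we get $\nu(F_1,Q_1)=\nu(F_2,Q_2)$. By Lemma \ref{lem:monodromy}, the sets $\{Q:Q(v_i)=0\}$ cover all sheets and meet pairwise in each parity. So $\nu(F,Q)$ does not depend on $Q$, and (1) holds.

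For (2), consider the Teichm\"uller modular form
\[
T=\Tr^\epsilon F-2n_5^\epsilon\,\alpha J^{(6)} .
\]
Among the characteristics of parity $\epsilon$, exactly $2n_5^\epsilon$ are NS along $A_6$. Each of them contributes $\alpha J^{(5)}$ to the boundary value of the trace, and the R characteristics contribute zero. So $T$ vanishes along $\delta_0$. It has $f_1=0$, since it does not depend on the characteristic. Thus $T$ has type $0$, as does the zero form, and $\nu(T)=0$ by (1). This is the required equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
We have $n_5^+=528$, $n_5^-=496$, $n_6^+=2080$ and $n_6^-=2016$. Proposition \ref{prop:constant}(2) gives $\nu(Y)=\frac{31}{63}\nu_J$. So $J^{(6)}-Y=\frac{32}{63}\nu_J\sigma$ on the odd sheets, and $\nu_J\neq0$ by Lemma \ref{lem:nonzero}.

Now let $G$ be an even form of type $\alpha$. The odd form $\alpha Y$ has the same type. By Proposition \ref{prop:constant},
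\[
\frac{33}{65}\,\alpha\,\nu_J=\nu(G)=\nu(\alpha Y)=\frac{31}{63}\,\alpha\,\nu_J .
\]
Hence $\alpha=0$.
\end{proof}

\subsection{Non-existence of the ansatz}

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Let $F\in\F_g^+$ be a cusp form. By \eqref{eq:rhocusp}, we have to show that $\kappa:=\Psi^gF$ is zero. Replacing $F$ with the cusp form $\Psi^{g-6}F$, we may assume that $g=6$. Put
\[
G=F-\kappa D_I^{(6)} .
\]
By \eqref{eq:eigen} and Proposition \ref{prop:kernel}(3), we have
\[
\Phi G=-\kappa cJ^{(5)},\qquad \Phi'G=0,\qquad c\neq0 .
\]

By \eqref{eq:rhocusp} and \eqref{eq:rhoD}, we have $\rho(G)=0$. So $\rho(\Psi G)=0$, and $\Psi G$ is a multiple of $J^{(5)}$ by Proposition \ref{prop:kernel}(1). We claim that this multiple is zero. Let $C\subset\PP^4$ be the intersection of a quadric of rank three with two general quadrics. It misses the vertex of the first quadric, and is a smooth canonical curve of genus five which is not trigonal. So $J^{(5)}(C)\neq0$ by Theorem \ref{thm:GSM}. The planes in the quadric of rank three cut out a spin structure $\eta$ on $C$ with $h^0(\eta)=2$. By Proposition \ref{prop:terms}(2), we have $\Psi G(C,\eta)=0$. This proves the claim.

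By Proposition \ref{prop:terms}(3), the form $G$ has $f_1=0$, so it has type $-\kappa c$. Theorem \ref{thm:obstruction} gives $\kappa=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Suppose that there is a solution in genus $g\geq6$. By (A2), the restriction of $\Xi^{(6)}$ to the curves with an even elliptic tail is $\xi\,\Xi^{(5)}$, so $\Xi^{(6)}$ is a cusp form. Applying (A2) repeatedly gives $\rho(\Xi^{(6)})=\xi^{\otimes6}\neq0$. This contradicts Theorem \ref{thm:cusp}.
\end{proof}

\end{document}
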